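\documentclass[11pt]{article}
\usepackage[body={16.6cm,23cm}]{geometry}
\usepackage{amsmath,amssymb,cite}

\newcommand{\ii}{\mathsf{i}}
\newcommand{\bs}{{\boldsymbol s}}
\newcommand{\bG}{{\boldsymbol\Gamma}}
\newcommand{\E}{\mathbb E}
\newcommand{\ER}{\mathbb E_{\mathbb R}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vt}{\vartheta}

\begin{document}

\vglue 2cm
\begin{center}
{\Large\bf A solvable directed polymer with complex weights}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1cm}

\begin{abstract}
We prove Tracy--Widom fluctuations for a directed polymer on the square
lattice whose random weights are complex, so that different paths interfere.
The weights come from the strong coupling solution of the star-triangle
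relation, in which a spin has one real and one integer component. The law of
the partition function is found exactly, as a determinant of sums and integrals
of gamma functions. For the isotropic model, in every direction, the logarithm
of its modulus has GUE fluctuations of order $n^{1/3}$, and its phase becomes
uniform and independent of the modulus.
\end{abstract}

\newpage

A directed polymer is a sum, over directed lattice paths, of products of random
weights. For positive weights on a planar lattice, the logarithm of the sum over
paths of length $n$ is expected to fluctuate on the scale $n^{1/3}$, according
to the GUE Tracy--Widom law \cite{TW}. This has been proved in several solvable
cases, such as the log-gamma and beta polymers \cite{BCR,BC}. Weights that are
not positive were introduced to describe quantum interference in hopping
conduction \cite{NSS}. Whether the same fluctuations survive the cancellations
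between paths is a question going back to \cite{MKSW,Zhang}. Simulations of
localised systems support the Tracy--Widom law \cite{SOP}, and the free energy
is understood on trees \cite{CD,DES,MM}. To our knowledge, however, neither the
limit law nor the exponent $1/3$ has been established for any planar polymer
with interference.

In \cite{Kels}, Kels extended a calculation of Bazhanov, Mangazeev and Sergeev
\cite{BMS} and found the strong coupling limit of a hyperbolic solution of the
star-triangle relation. In this limit the weights concentrate near the integers,
and resolving the peaks replaces each spin by a ``dual spin'' with an integer
and a real component. The edge weights become ratios of gamma functions, and the
single-spin weight becomes a sum of two squares. Here we use dual spins to answer
the above question for a family of polymers. We regard the two components as the
Fourier variables of the phase and of the log-modulus of a complex number. The
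gamma function weight is then the characteristic function of a probability law on
$\C$, which we take as the disorder. The polymer is solved by a gas of dual
spins, and this gas is determinantal because a sum of two squares factorises.
On a large lattice the real component produces the Tracy--Widom law. The integer
component freezes at zero, which makes the phase uniform.

Our model is a complex counterpart of the beta polymer of Barraquand and Corwin
\cite{BC}, and their moment formula is one input to the proof. Determinants of
the shape found below were obtained for fishnet Feynman diagrams by Derkachov,
Kazakov and Olivucci \cite{DKO}, using separation of variables. We argue
differently. The idea that an integral over $\C^d$ is a Hermitian combination of
real periods goes back to \cite{DF,Aomoto}, and we identify the combination by
theorems of Deligne \cite{Deligne} and Katz \cite{Katz}. The passage to a
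Fredholm determinant and its limit follows the general pattern of \cite{BCR}.

Consider the lattice of sites $(i,j)$ with $i,j\geq1$. Fix $a,b,c>0$ with
$a+b+c=1$, and write $\nu=a+b$ and $\gamma(x)=\Gamma(x)/\Gamma(1-x)$. To the
sites we assign independent complex variables $B_{ij}$ with the law
\begin{align}\label{law}
\frac{|z|^{2a-2}\,|1-z|^{2b-2}}{\pi\,\gamma(a)\gamma(b)\gamma(c)}\;d^2z\;.
\end{align}
We call $(a,b)$ the parameters of this law. The edge from $(i,j)$ to $(i,j+1)$
has weight $B_{ij}$, and the edge from $(i,j)$ to $(i+1,j)$ has weight
$1-B_{ij}$. The partition function is
\begin{align}\label{Z}
Z=Z_{m,n}=\sum_{\text{paths }(1,1)\to(m,n)}\ \ \prod_{\text{edges of the path}}(\text{weight})\;.
\end{align}
We assume $m,n\geq2$, and $t=m+n-2$ denotes the length of a path. The ratio of
the weights of the two paths around a face has a density on $\C$, so no gauge
transformation removes the phases. Since $Z$ is a nonzero polynomial in the
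$B_{ij}$, it is almost surely nonzero. Also $\E|Z|^q<\infty$ for $0<q<2c$.

Let us now introduce the dual spins. For $k\in\Z$ and $w\in\C$ put\footnote{A
number added to a dual spin is added to both $s$ and $s'$. When $k=0$ we write
$w$ in place of $\bs$, so that $\bG(w)=\gamma(w)$.}
\begin{align}
\bs=(s\,|\,s')=\big(w+\tfrac k2\,\big|\,w-\tfrac k2\big)\;,\qquad
z^{\bs}=|z|^{2w}e^{\ii k\arg z}\;,\qquad
\bG(\bs)=\frac{\Gamma(s)}{\Gamma(1-s')}\;.
\end{align}
With $r=\re w$ and $\zeta=|k|/2+\ii\im w$, the reflection formula and
Stirling's formula give
\begin{align}\label{stirling}
|\bG(\bs)|=\left|\frac{\Gamma(r+\zeta)}{\Gamma(1-r+\zeta)}\right|
\sim|\zeta|^{2r-1}\qquad(\zeta\to\infty)\;,
\end{align}
uniformly for bounded $r$. Let $\cE(u)=e^{u-\bar u}$, and let
$\cF[\phi](p)=\pi^{-1}\int\phi(u)\cE(-up)\,d^2u$ be the Fourier transform. The
classical gamma and beta integrals over $\C$ (see \cite{MN}) read
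\begin{align}\label{beta}
\cF[u^{\bs-1}]=\bG(\bs)\,p^{-\bs}\quad(0<r<1)\;,\qquad
\E\,B^{\bs}=\frac{\gamma(\nu)\,\bG(a+\bs)}{\gamma(a)\,\bG(\nu+\bs)}\quad(-a<r<c)\;.
\end{align}
Up to a constant, the sign $(-1)^k$ and a shift of $w$, the last expression is
$\bG(\frac{1-b}2+\bs)\bG(\frac{1-b}2-\bs)$. The edge weight of \cite{Kels} with
spectral parameter $b$ is, up to normalisation, a product of two such factors.
This is the origin of the law \eqref{law}. We work directly with the limiting
weights from now on.

We write $\int d\bs=\sum_{k\in\Z}\int dw/(2\pi\ii)$ and define
\begin{align}\label{W}
W(u)=\int d\bs\;\widehat W(\bs)\,u^{\bs}\;,\qquad
\widehat W(\bs)=\frac{\bG(a+\bs)^{t}}{\bG(1+\bs)^m\,\bG(\nu+\bs)^n}\;.
\end{align}
The poles of $\widehat W$ have either $s,s'\leq-a$ or $s,s'\geq0$. For each $k$
the contour runs upwards, with the first family on its left and the second on
its right. For large $|\zeta|$ it coincides with a line $\re w=r_0$. There
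$\widehat W=O(|\zeta|^{C-4r_0})$ by \eqref{stirling}. Thus for large $r_0$ the
integral converges absolutely, with any given number of derivatives, and does
not depend on $r_0$. With contours of the same kind, summation of residues gives
\begin{align}\label{MB}
\cE(u)=\int d\bs\,\frac{u^{\bs}}{\bG(1+\bs)}\;,\qquad
\cJ(u)=\int d\bs\,\widehat\cJ(\bs)\,u^{\bs}\;,\qquad
\widehat\cJ(\bs)=\frac{\gamma(\nu)}{\bG(1+\bs)\bG(\nu+\bs)}\;,
\end{align}
where $\cJ$ is the real combination of modified Bessel functions
\begin{align}
\cJ(u)=\Gamma(\nu)^2\,|u|^{c}\,\big(|I_{-c}(2\sqrt u)|^2-|I_{c}(2\sqrt u)|^2\big)\;.
\end{align}
It is continuous and $\cJ(0)=1$. The relation
$I_{-c}=I_c+\frac2\pi\sin(\pi c)K_c$ shows that $\cJ(u)=O(|u|^{c-1/2})$ at
infinity. Hence
\begin{align}
F(u)=\E\,\cJ(uZ)
\end{align}
is a real continuous function of polynomial growth, with $F(0)=1$. Put
$\vt=u\partial_u$ and $\bar\vt=\bar u\partial_{\bar u}$. Our first result is as
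follows.

\medskip
\noindent(I) {\it For all $a,b,c$ and $m,n$ as above,}
\begin{align}\label{exact}
\E\,\cJ(uZ_{m,n})=\frac{D(u)}{D(0)}\;,\qquad
D(u)=\det\big[\vt^{\,i}\bar\vt^{\,j}W(u)\big]_{i,j=0}^{m-1}\;.
\end{align}

\noindent Expanding the determinant gives the gas of dual spins mentioned above,
\begin{align*}
D(u)=\frac1{m!}\int\prod_{i<j}(s_i-s_j)(s'_i-s'_j)\ \prod_{i=1}^m\widehat W(\bs_i)\,u^{\bs_i}\,d\bs_i\;.
\end{align*}
Its pair interaction is, up to a constant, the single-spin weight of \cite{Kels}
at $\bs_i-\bs_j$.

The second result concerns the isotropic model $a=b\in(0,1/2)$. Here $Z_{m,n}$
and $Z_{n,m}$ have the same law, so it suffices to take $m\leq n$. Let
\begin{align}\label{G}
G(w)=(m+n)\log\gamma(a+w)-m\log\gamma(w)-n\log\gamma(2a+w)\;.
\end{align}
We will see that $G''$ has exactly one zero $\lambda$ in $(0,c)$, and that
$G'''(\lambda)>0$. Put $\xi=G'(\lambda)$ and $\sigma=(G'''(\lambda)/2)^{1/3}$.

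\medskip
\noindent(II) {\it Let $a=b$, fix $0<\tau\leq1$, and let
$m=\lfloor\tau n\rfloor$. As $n\to\infty$ the ratios $\xi/n$ and
$\sigma/n^{1/3}$ converge, the second to a positive limit, and}
\begin{align}\label{limit}
\left(\frac{\log|Z_{m,n}|^2-\xi}{\sigma}\,,\ \frac{Z_{m,n}}{|Z_{m,n}|}\right)
\longrightarrow(\chi,\,e^{\ii\Theta})
\end{align}
{\it in distribution. Here $\chi$ has the GUE Tracy--Widom distribution function
$F_2$, and $\Theta$ is uniform on $[0,2\pi)$ and independent of $\chi$.}
\medskip

Let us begin the proof of (I) with the real model. The symbol $\ER$ will mean
that each variable with parameters $(a,b)$ is replaced by an ordinary beta
variable on $[0,1]$, with density proportional to $z^{a-1}(1-z)^{b-1}$. Let
$\tilde Z(t,l)=B_{t,l}\tilde Z(t-1,l)+(1-B_{t,l})\tilde Z(t-1,l-1)$, with
$\tilde Z(0,l)=\mathbf 1_{l\geq1}$. By \cite[Proposition 1.11]{BC}, for
$l_1\geq\dots\geq l_k\geq1$,
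\begin{align}\label{BCmom}
\ER\prod_{i=1}^k\tilde Z(t,l_i)=\Big\langle\prod_{i=1}^k
\frac{(a+z_i)^t}{z_i^{\,l_i}(\nu+z_i)^{t+1-l_i}}\Big\rangle\;,\qquad
\langle P\rangle=\oint P\,\prod_{i<j}\frac{z_i-z_j}{z_i-z_j-1}\prod_i\frac{dz_i}{2\pi\ii}\;.
\end{align}
All contours surround $0$ and exclude $-\nu$, and the contour of $z_i$ surrounds
that of $z_j+1$ for $i<j$. The differences $\tilde Z(t,l)-\tilde Z(t,l-1)$ obey
the recursion for \eqref{Z}, so the one with $l=m$ has the law of $Z$. This
leads to the formula of Thiery and Le Doussal \cite{TLD},
\begin{align}\label{mom}
\ER Z^k=(\nu)_k\,M_k\;,\qquad
M_k=\Big\langle\prod_{i=1}^k\frac{(a+z_i)^t}{z_i^{\,m}(\nu+z_i)^n}\Big\rangle\;.
\end{align}
For completeness we recall why. Encode an extra factor $1$ or $(\nu+z_i)^{-1}$
in the integrand by a letter $\mathsf x$ or $\mathsf y$ in the $i$th place of a
word. The bracket vanishes on $z_i-z_{i+1}-1$ times a function symmetric in
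$z_i,z_{i+1}$, so we may impose $[\mathsf x,\mathsf y]=\mathsf y^2$. The $k$th
power of the difference corresponds to
$Q_k=\sum_j(-1)^j\binom kj\mathsf x^{k-j}(\mathsf x-\nu\mathsf y)^j$. Since
$Q_{k+1}=[\mathsf x,Q_k]+\nu Q_k\mathsf y$, induction gives
$Q_k=(\nu)_k\mathsf y^k$, which is \eqref{mom}.

Now consider the series
\begin{align}
f(u)=\ER\,{}_0F_1(;\nu;uZ)=\sum_{k\geq0}M_k\,\frac{u^k}{k!}\;.
\end{align}
In $M_k$ replace $z^{-m}$ by $\prod_{j=1}^m(z-x_j)^{-1}$, with small distinct
$x_j$. Taking the residue of the innermost variable at $x_i$ replaces $x_i$ by
$x_i+1$ in the remaining integral. Iterating, one obtains
\begin{align*}
\frac{M_k}{k!}=\sum_{l_1+\dots+l_m=k}\frac{\Delta(x+l)}{\Delta(x)}\prod_{i=1}^m c_{l_i}(x_i)\;,
\qquad c_l(z)=\frac{(a+z)_l^{\,t}}{(\nu+z)_l^{\,n}\,\prod_j(1+z-x_j)_l}\;,
\end{align*}
where $\Delta$ is the Vandermonde determinant. The induction on $k$ reduces to
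Lagrange's identity
$\sum_i\prod_j(x_i+l_i-x_j)\big/\prod_{j\neq i}(x_i+l_i-x_j-l_j)=k$. So the
deformed series equals
$u^{-\sum x_i}\det[\vt^{j-1}y(x_i)]/\Delta(x)$, with $y(z)=\sum_l c_l(z)u^{z+l}$.
Letting all $x_j\to0$, we find that $f$ is a constant multiple of the Wronskian,
with respect to $\vt$, of the $m$ Frobenius solutions with exponent $0$ of
\begin{align}\label{ode}
\vt^m(\vt-c)^n\,y=u\,(\vt+a)^t\,y\;.
\end{align}

The next step transfers the differential equations of $f$ to $F$. For this step
let $a,b$ be rational. Operators in a holomorphic variable act on distributions
on $\C$ through the Wirtinger derivative. Let $Y$ be a nonconstant polynomial in
$d$ independent variables, of degree at most one in each. Suppose that the $j$th
variable has rational parameters $(a_j,\nu-a_j)$, and let $\kappa\in(0,\nu)$ be
rational. We claim the following.

\medskip
\noindent(i) {\it If an operator $\ell\in\C[p,\partial_p]$ annihilates
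$\ER(p-Y)^{-\kappa}$ for large $p$, then the distribution
$\ell\,\E|p-Y|^{-2\kappa}$ has finite support.}
\medskip

\noindent To see this, consider the form
\begin{align*}
\omega_p=(p-Y(z))^{-\kappa}\prod_{j=1}^d z_j^{a_j-1}(1-z_j)^{\nu-a_j-1}\,dz_1\cdots dz_d\;.
\end{align*}
It is single-valued on a finite cyclic cover of the complement of the divisors
$z_j=0$, $z_j=1$ and $Y=p$. By equivariant resolution of singularities and
generic smoothness, these covers are dense open subsets of the fibres $X_p$ of a
smooth projective family with an action of the covering group, for $p$ outside a
finite set $\Sigma$. Let $\mathbb V$ be the part of $H^d(X_p,\C)$ on which the
group acts by the same character as on $\omega_p$. It is a polarisable complex
variation of Hodge structure on $\C\setminus\Sigma$.

A rational $d$-form on $X_p$ is holomorphic exactly when it is square
integrable. Up to a constant, $\int|\omega_p|^2$ is $\E|p-Y|^{-2\kappa}$, which is
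finite for almost every $p$. After enlarging $\Sigma$, therefore, $\omega_p$ is
a holomorphic section of $\mathbb V^{d,0}$. Any element of $\mathbb V^{d,0}$ is
$P\omega_p$, where $P$ is a rational function with poles at most on the above
divisors. All the exponents in $\omega_p$ lie in $(-1,0)$, so square
integrability excludes these poles. At $z_j=\infty$ it requires
$\deg_{z_j}P<1-\nu+\kappa<1$. Thus $P$ is constant, and $\mathbb V^{d,0}$ has
rank one.

By Deligne's theorem \cite[Proposition 1.13]{Deligne}, a polarisable complex
variation of Hodge structure on a smooth quasi-projective variety is a direct
sum of subvariations whose local systems are irreducible. The line
$\mathbb V^{d,0}$ lies in one summand $\mathbb V_0$. Write
$\omega_p=\sum_i\omega_i(p)e_i$ in a local flat basis of $\mathbb V_0$. The flat
functionals on $\mathbb V_0$ whose value on $\omega_p$ is annihilated by $\ell$
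form a monodromy invariant subspace. This subspace is nonzero. Indeed, for large
$p$ the product of Pochhammer loops around $z_j=0,1$ lifts to a closed cycle,
whose period is a nonzero multiple of $\ER(p-Y)^{-\kappa}$. Hence
$\ell\,\omega_i=0$ for all $i$. The intersection form is flat, so
$\int|\omega_p|^2=\sum h_{ij}\,\omega_i\overline{\omega_j}$ with constant
$h_{ij}$. This function is annihilated by $\ell$ outside $\Sigma$, which proves (i).

We now use (i) to prove the following.

\medskip
\noindent(ii) {\it Every operator $L\in\C[u,\vt]$ with $Lf=0$ satisfies $LF=0$
on $\C^\times$.}
\medskip

\noindent Let $\phi=\sum\phi_ku^k$ be a power series with $L\phi=0$, and let
$\Phi$ be a continuous function of polynomial growth on $\C$. Put
\begin{align*}
\phi_\kappa(p)=\sum_k(\kappa)_k\,\phi_k\,p^{-\kappa-k}\;,\qquad
\Phi_\kappa=\gamma(\kappa)^{-1}\cF\big[\,|u|^{2\kappa-2}\Phi\,\big]\;.
\end{align*}
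Let $L_\kappa$ be obtained from $L$ by the substitution $u\to-\partial_p$,
$\vt\to-p\partial_p-\kappa$. Then $L_\kappa\phi_\kappa=0$. The inverse Fourier
transform of $\gamma(\kappa)L_\kappa\Phi_\kappa$ equals $|u|^{2\kappa-2}L\Phi$ on
$\C^\times$. If $L_\kappa\Phi_\kappa$ has finite support, this inverse transform
is real analytic on all of $\C$. Suppose this happens for two values with
$0<\kappa-\kappa'<1/2$. We then have two real analytic functions that differ by
the factor $|u|^{2(\kappa-\kappa')}$. Their orders of vanishing at $0$ cannot
both be integers, so both functions are zero, and $L\Phi=0$ on $\C^\times$.

We apply this observation twice. First take $\phi=\ER\,e^{uY}$ and
$\Phi=\E\,\cE(uY)$. Then $\phi_\kappa=\ER(p-Y)^{-\kappa}$, and
$\Phi_\kappa=\E|p-Y|^{-2\kappa}$ by \eqref{beta}. So (i) shows that every $L$
which annihilates $\ER\,e^{uY}$ annihilates $\E\,\cE(uY)$ on $\C^\times$. The
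same is then true for operators with Laurent polynomial coefficients.

Next take $\phi=f$ and $\Phi=F$. Let $B'$ be an independent variable with
parameters $(\kappa,\nu-\kappa)$, and let $Y=B'Z$. This has degree at most one in
each variable, since a path visits a site at most once. We have
\begin{align}\label{laplace}
f_\kappa(p)=p^{-\kappa}\,\ER\,e^{Y/p}\;,\qquad
F_\kappa(p)=|p|^{-2\kappa}\,\E\,\cE(Y/p)\quad(p\neq0)\;.
\end{align}
The first formula follows from $\ER B'^k=(\kappa)_k/(\nu)_k$. For the second, fix
$Z$, pair both sides with a test function on $\C^\times$, and insert \eqref{MB}.
The integrands now decay rapidly, so the contours can be straightened to a line
in $-\kappa<\re w<0$. By \eqref{beta}, the two integrands agree because
$\widehat\cJ(\bs)\bG(\kappa+\bs)=\gamma(\kappa)\,\E B'^{\bs}/\bG(1+\bs)$. It
remains to average over $Z$. By \eqref{laplace} and the first application,
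$L_\kappa F_\kappa$ is supported at $p=0$ for every rational
$\kappa\in(0,\nu)$. This proves (ii).

Let us turn to the right side of \eqref{exact}, for arbitrary $a,b$. The shift
$s\to s+1$ multiplies $\widehat W$ by $(a+s)^t(1+s)^{-m}(\nu+s)^{-n}$. The same
holds for $s'$, because $m+n-t$ is even. Both the contour and its shift separate
the two families of poles of $s^m(s-c)^n\widehat W$. Hence $W$ satisfies
\eqref{ode} in $u$, and likewise in $\bar u$. Locally, therefore,
$W=\sum C_{\alpha\beta}\,y_\alpha\overline{y_\beta}$, where the $y_\alpha$ are
solutions with leading terms $(\log u)^i$, $i<m$, and $u^c(\log u)^j$, $j<n$.

The matrix $C$ is read off from the residues at $\bs=(0\,|\,0)$ and $(c\,|\,c)$.
These poles have exact orders $m$ and $n$. They contribute a polynomial in
$\log u+\log\bar u$ of degree $m-1$, and $|u|^{2c}$ times one of degree $n-1$.
So $C$ consists of two blocks, each triangular with respect to a nonzero
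antidiagonal, and is invertible. The Wronskian of \eqref{ode} is a multiple of
$u^{nc}$, and we conclude that
\begin{align}\label{bigW}
\mathsf W=\big[\vt^{\,i}\bar\vt^{\,j}W\big]_{i,j=0}^{m+n-1}
\qquad\text{has}\qquad\det\mathsf W=\text{const}\cdot|u|^{2nc}\neq0\;.
\end{align}
By \eqref{W}, its entries are bounded by a power of $|u|+|u|^{-1}$.

To find $D(0)$, use $\bG(1+\bs)=-ss'\bG(\bs)$ and introduce
\begin{align}
g(\bs)=(-ss')^m\,\widehat W(\bs)=\frac{\bG(a+\bs)^t}{\bG(\bs)^m\,\bG(\nu+\bs)^n}\;,
\qquad h(v)=g(v)\,|u|^{2v}\;.
\end{align}
Move the contour into $\re w\geq r$, where $0<r<\min(c,1/2)$. Only the pole
$(0\,|\,0)$ is crossed. Hence $D=\pm\det(\mathsf R-\mathsf N)$, where for
$1\leq i,j\leq m$
\begin{align}\label{RN}
\mathsf R_{ij}=\operatorname*{Res}_{v=0}\frac{h(v)}{v^{\,i+j}}\;,\qquad
\mathsf N_{ij}=\int d\bs\,\frac{g(\bs)\,u^{\bs}}{s^{\,i}\,s'^{\,j}}\;,\qquad
(\mathsf R^{-1})_{ij}=\operatorname*{Res}_{v=0}\frac{v^{\,i+j-2}}{h(v)}\;.
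\end{align}
The last formula holds because $h$ has a zero of exact order $m$ at $0$. For the
same reason $\det\mathsf R$ is a nonzero constant. As $u\to0$ we have
$\mathsf N=O(|u|^{2r})$, while $\mathsf R^{-1}$ is polynomial in $\log|u|$. Thus
$D(u)$ has a nonzero limit $D(0)$, and
\begin{align}\label{finite}
D(u)/D(0)=\det(1-\mathsf R^{-1}\mathsf N)\;.
\end{align}

We can now complete the proof of (I). Both sides of \eqref{exact} are continuous
in $(a,b)$, so we may assume that $a,b$ are rational, $a\neq b$ and $a\neq1/2$.
We use the following case of Katz's theorem
\cite[Theorem 3.6 and Corollary 3.6.1]{Katz}. Suppose that a hypergeometric
equation of type $(N,N-2)$ is irreducible, is not Kummer induced, and has no
self-dual twist by a power of $u$. Then its differential Galois group contains
$SL_N$.

Equation \eqref{ode} has $N=m+n$, exponents $0$ and $c$ at the origin, and the
single exponent $-a$, of multiplicity $t$, in its regular part at infinity. It is
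irreducible since $-a\not\equiv0,c$ modulo $\Z$. It is not Kummer induced, since
no nontrivial shift modulo $\Z$ preserves $\{-a\}$. A self-dual twist would
require the reflection $x\mapsto-2a-x$ to preserve $\{0,c\}$ modulo $\Z$, which
forces $a=1/2$ or $a=b$. The theorem therefore applies, and the $m$th exterior
power of \eqref{ode} is irreducible over $\C(u)$.

Write this exterior power as $\vt f_I=\sum_J\mathsf A_{IJ}f_J$. Here $f_I$ is the
minor formed from the derivatives $\vt^i$, $i\in I$, of $m$ solutions, and
$\mathsf A$ is polynomial in $u$. Choose the solutions so that $f_{I_0}=f$ for
$I_0=\{0,\dots,m-1\}$. By irreducibility there are differential operators $P_I$
with rational coefficients such that $f_I=P_If$ and $P_{I_0}=1$. The operators
$\vt P_I-\sum_J\mathsf A_{IJ}P_J$ annihilate $f$. By (ii), and since $F$ is real,
the matrix $\mathsf H_{IJ}=P_I\overline{P_J}F$ satisfies
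\begin{align}\label{system}
\vt\mathsf H=\mathsf A\mathsf H\;,\qquad\bar\vt\mathsf H=\mathsf H\mathsf A^*
\end{align}
outside a finite set. This system is nonsingular on $\C^\times$, so $\mathsf H$
extends to a real analytic solution there.

The $m$th exterior power $\mathsf H_0$ of $\mathsf W$ is an invertible solution of
\eqref{system}. Hence $\mathsf T=\mathsf H\mathsf H_0^{-1}$ is holomorphic on
$\C^\times$, and $\vt\mathsf T=[\mathsf A,\mathsf T]$. By \eqref{bigW} and
\eqref{system}, each derivative of $\mathsf H_0^{-1}$ is bounded by a power of
$|u|+|u|^{-1}$. For $u$ near $0$ or $\infty$, write $\mathsf T(u)$ as a smooth
radial average over the disc of radius $|u|/2$ about $u$, and integrate by parts
to remove the derivatives from $F$. This bounds $\mathsf T$ by such a power too.
So $\mathsf T$ is a rational endomorphism of an irreducible system, and by Schur's
lemma it is a constant scalar. The $(I_0,I_0)$ entries of $\mathsf H$ and
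$\mathsf H_0$ are $F$ and $D$. Since $F(0)=1$, the formula \eqref{exact} follows.

Now consider the limit of a large lattice, with $a=b$ and $m\leq n$. Let
$\Psi=(\log\gamma)'$. For real $y$ put
\begin{align*}
\rho_y(q)=\frac1{q(q^2+y^2)}\;,\qquad S_y(x)=\sum_{j\in\Z}\rho_y(|x+j|)\;,\qquad
T_y(x)=\int_x^{x+a}S_y(x')\,dx'\;.
\end{align*}
We use $S_y$ on $(0,1)$ and $T_y$ on $(0,1-a)$. Each is symmetric about the
midpoint of its interval. The series for the digamma function gives
\begin{align}\label{digamma}
\Psi''(x)=-2S_0(x)\;,\qquad\re\Psi(x+\ii y)-\Psi(x)=y^2S_y(x)\;.
\end{align}
In particular $G''(w)=2nT_0(w+a)-2mT_0(w)$. The function $T_0$ is strictly
log-convex, being an integral of sums of such functions. So $T_0(w+a)/T_0(w)$ has
positive derivative on $(0,c)$. It increases from $0$ to $\infty$, and equals $1$
at $w=c/2=1/2-a$. Thus $\lambda$ exists, is unique, depends continuously on $m/n$
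and satisfies $\lambda\leq c/2$. Moreover $G'''(\lambda)>0$, and $G''<0$ on
$(0,\lambda)$. This gives the statements about $\xi$ and $\sigma$ in (II).

Define
\begin{align*}
U(v)&=\re\big[G(v)-G(\lambda)-\xi(v-\lambda)\big]\;,\\
V(r,\zeta)&=\log\big|\bG(a+\bs)^2g(\bs)\big|-G(\lambda)-\xi(r-\lambda)\;.
\end{align*}
Then $V(r,\ii y)=U(r+\ii y)$. By \eqref{stirling}, for $0<r<c$ the function $V$
extends to a harmonic function of $\zeta$ on $\re\zeta\geq0$. This will allow us
to control every value of the integer spin by the value $k=0$. The basic
inequality is
\begin{align}\label{vertical}
U(\lambda+\ii y)=y^2\,nT_0(\lambda+a)\left[\frac{T_y(\lambda)}{T_0(\lambda)}
-\frac{T_y(\lambda+a)}{T_0(\lambda+a)}\right]\leq0\;,
\end{align}
and it is strict if $m<n$ and $y\neq0$. The equality follows from
\eqref{digamma} and $G''(\lambda)=0$. For the sign, direct differentiation gives
$0<\rho_y''\leq12\rho_y/q^2$, with equality on the right when $y=0$. For $y\neq0$
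the ratio $\rho_y/\rho_0$ increases with $q$, while $q^{-2}$ decreases.
Chebyshev's integral inequality then gives $T_y''/T_y<T_0''/T_0$. So
$T_0T_y'-T_yT_0'$ is strictly decreasing, and it vanishes at the midpoint
$(1-a)/2$. Hence $T_y/T_0$ strictly decreases with the distance from this
midpoint. The point $\lambda$ is at least as far from it as $\lambda+a$, and
strictly farther if $\lambda<c/2$. This proves \eqref{vertical}.

From now on $m=\lfloor\tau n\rfloor$, $n$ is large, and $r=\lambda+1/\sigma$. The
positive constants $C,\epsilon$ do not depend on $n$ and may change from line to
line. For a sufficiently small fixed $\delta<1/2$, we claim that on the lines
$\re w=r$
\begin{align}
V(r,\ii y)&\leq C-\sigma^2y^2/2&&(|y|\leq\delta)\;,\label{near}\\
|\bG(a+\bs)|^{-2}\,e^{V(r,\zeta)}&\leq C\,e^{-\epsilon n^{2/3}}(1+|\zeta|)^{-4/\sigma}
&&(|\zeta|\geq\delta)\;.\label{far}
\end{align}
The first bound follows from \eqref{vertical} by integrating
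$G'(\lambda+z)-\xi=\sigma^3z^2+O(n|z|^3)$ horizontally. For the second, Stirling's
formula shows that $\partial_rV$ and $\partial_r^2V$ are $O(n)$ between $\lambda$
and $r$, uniformly in $\zeta$.

Suppose first that $\tau<1$. Then
$V(\lambda,\zeta)=-2a(n-m)\log|\zeta|+O(n)$ at infinity. By \eqref{vertical} and
the maximum principle, $V(\lambda,\zeta)<0$ for $\zeta\neq0$. Since $V/n$ depends
continuously on $m/n$, we get
$V(\lambda,\zeta)\leq-\epsilon n(1+\log(1+|\zeta|))$ for $|\zeta|\geq\delta$.
Moving from $\lambda$ to $r$ costs $O(n/\sigma)$, and \eqref{far} follows.

If $\tau=1$, then $m=n$, $a+\lambda=1/2$, and $V(\lambda,\zeta)$ vanishes
identically. We use instead the harmonic function $\partial_rV(\lambda,\zeta)$.
On the imaginary axis it equals $2ny^2(S_y(1/2)-S_y(\lambda))$, which is negative
for $y\neq0$ because $S_y$ is strictly convex. At infinity it tends to
$-\xi=2n(\Psi(\lambda)-\Psi(1/2))<0$. So it is at most $-\epsilon n$ for
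$|\zeta|\geq\delta$, and there $V(r,\zeta)\leq-\epsilon n/\sigma+Cn/\sigma^2$.
Finally $|\bG(a+\bs)|^{-2}\leq C(1+|\zeta|)^{-4/\sigma}$ by \eqref{stirling}.
This proves \eqref{far} in both cases.

We also need a closed curve $\mathcal L$ that winds once positively around $0$,
consists near $\lambda$ of the two rays $\arg(v-\lambda)=\pm2\pi/3$, and satisfies
\begin{align}\label{loop}
-a+\epsilon\leq\re v\leq\lambda\;,\qquad U(v)\geq\epsilon n\,|v-\lambda|^3
\qquad(v\in\mathcal L)\;.
\end{align}
We construct it first for the limit of $U/n$, in which $m/n$ is replaced by
$\tau$. Consider the half-strip $-a<\re v<\lambda$, $\im v>0$. There $U$ is
harmonic, and it is bounded above at infinity. It is nonpositive on the right
side by \eqref{vertical}, and on $[0,\lambda]$ because $G''<0$ on $(0,\lambda)$.
On the left side,
\begin{align*}
\re G(-a+\ii y)=m\log\frac{a^2+y^2}{y^2}+(n-m)\log
\left|\frac{\Gamma(\ii y)}{\Gamma(a+\ii y)}\,\frac{\Gamma(1-a+\ii y)}{\Gamma(1+\ii y)}\right|\;.
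\end{align*}
By the product formula for $\Gamma$, this decreases from $+\infty$ as $y$
increases from $0$.

Let $\Omega$ be the component of $\{U>0\}$ in the half-strip that contains the
beginning of the ray $\arg(v-\lambda)=2\pi/3$. By the Phragm\'en--Lindel\"of
principle, $\Omega$ has a boundary point at which $U>0$, possibly $U=+\infty$.
This point lies on $[-a,0)$ or on the left side. In the second case $U$ stays
positive along the left side down to $-a$. In either case the ray can be
continued, within the half-strip and within $\{U>0\}$, to a point of $(-a,0)$.
Adding the mirror image gives a closed curve. For finite $n$, translate it so
that it passes through $\lambda$. Then \eqref{loop} follows from Taylor's formula
near $\lambda$ and from continuity elsewhere.

Let us now write \eqref{finite} as a Fredholm determinant on $\mathcal L$. The
integrand of $\mathsf N_{ij}$ is $O(|\zeta|^{-2a(n-m)-4(a+\re w)})$. This exponent
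is less than $-2$ for $\re w\geq r$, so the contours can be straightened to
$\re w=r$. The only pole of $1/h$ in the strip \eqref{loop} is $0$. By \eqref{RN},
$F$ is therefore the Fredholm determinant of the finite rank kernel
$h(v)^{-1}\sum_{i,j}v^{i-1}\mathsf N_{ij}v'^{\,j-1}$ on $\mathcal L$, with measure
$dv/(2\pi\ii)$.

The points $s$ and $s'$ lie outside the strip. For $k=0$ this is because
$r>\lambda$. For $k\neq0$ one of them has real part at least $r+1/2$, and the
other at most $r-1/2\leq-a+1/\sigma$. Now
$\sum_{i=1}^mv^{i-1}s^{-i}=(1-(v/s)^m)/(s-v)$. The terms with $v^m$ contribute
nothing to the Fredholm series, since $v^m/h(v)$ is holomorphic in the strip.
Treating $v'$ and $s'$ in the same way, we obtain
\begin{align}\label{fredholm}
F(u)=\det(1-K)_{\mathcal L}\;,\qquad
K(v,v')=\frac1{g(v)|u|^{2v}}\int_{\re w=r}d\bs\,\frac{g(\bs)\,u^{\bs}}{(s-v)(s'-v')}\;.
\end{align}

Take $u=\exp(-(\xi+\sigma x)/2+\ii\alpha)$, with $x$ in a bounded real interval
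and $\alpha$ real. Then
\begin{align*}
\left|\frac{g(\bs)\,u^{\bs}}{g(v)|u|^{2v}}\right|
=\left|\frac{\gamma(a+v)}{\bG(a+\bs)}\right|^2
e^{V(r,\zeta)-U(v)-\sigma x(r-\re v)}\;,\qquad
|s-v|\,|s'-v'|\geq\frac{(1+|\zeta|)^2}{C\sigma^2}\;.
\end{align*}
Rescale $v=\lambda+\tilde v/\sigma$ and $w=\lambda+\tilde w/\sigma$. By
\eqref{near}--\eqref{loop}, the rescaled kernel $K/\sigma$ is bounded by
$Ce^{-\epsilon|\tilde v|^3}$. The sum and integral of
$(1+|\zeta|)^{-2-4/\sigma}$ is $O(\sigma)$. So the part with $|\zeta|\geq\delta$,
which includes all $k\neq0$, obeys the same bound with an extra factor
$e^{-\epsilon n^{2/3}}$. By dominated convergence the remaining part tends to
\begin{align*}
K_\infty(\tilde v,\tilde v')=\int_{\re\tilde w=1}\frac{d\tilde w}{2\pi\ii}\,
\frac{e^{\tilde w^3/3-x\tilde w-\tilde v^3/3+x\tilde v}}
{(\tilde w-\tilde v)(\tilde w-\tilde v')}\;.
\end{align*}
Insert
$e^{-x(\tilde w-\tilde v)}/(\tilde w-\tilde v)=\int_x^\infty e^{-z(\tilde w-\tilde v)}dz$
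and exchange the two resulting operators. This turns $K_\infty$ into the Airy
kernel on $(x,\infty)$, so $\det(1-K_\infty)=F_2(x)$. Only the terms with $k\neq0$
depend on $\alpha$. Hadamard's inequality justifies taking limits and differences
term by term in the Fredholm series, and gives
\begin{align}\label{Flimit}
F(u)\longrightarrow F_2(x)\;,\qquad F(u)=F(|u|)+O\big(e^{-\epsilon n^{2/3}}\big)\;,
\end{align}
uniformly in $x$ and $\alpha$.

It remains to recover the law of $Z$ from \eqref{Flimit}. Let
$X=(\log|Z|^2-\xi)/\sigma$, and let $\phi$ be a smooth function with compact
support in $\mathbb R$. Write $\widehat\cJ_k(w)$ for $\widehat\cJ(\bs)$. By
\eqref{MB},
\begin{align*}
A_k=\int\phi(x)\,e^{-\ii k\alpha}F(u)\,\frac{dx\,d\alpha}{2\pi}
=\E\left[e^{\ii k\arg Z}\int\frac{dp}{2\pi\ii\,\sigma}\,\widehat\cJ_k(p/\sigma)
\int\phi(x)\,e^{p(X-x)}dx\right]\;.
\end{align*}
The contour is the imaginary axis, indented to the left of $0$ when $k=0$. On the
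axis the inner integral decays rapidly in $p$, uniformly in $X$. The functions
$\widehat\cJ_0(w)+1/w$ and $\widehat\cJ_k(w)$, $k\neq0$, are smooth and of
polynomial growth there. Also $\widehat\cJ_k(0)\neq0$ for $k\neq0$, by
\eqref{stirling}. Consequently
\begin{align*}
A_0=\int\phi(x)\,\mathbb P(X<x)\,dx+O(1/\sigma)\;,\qquad
\sigma A_k=\widehat\cJ_k(0)\,\E\big[e^{\ii k\arg Z}\phi(X)\big]+O(1/\sigma)\quad(k\neq0)\;.
\end{align*}
By \eqref{Flimit}, $A_0\to\int\phi F_2\,dx$ and $\sigma A_k\to0$ for $k\neq0$. The
first limit says that $X$ converges in law to $\chi$. The second says that
$\E[e^{\ii k\arg Z}\phi(X)]\to0$ for every $k\neq0$. Together they prove (II).

As an example take $a=b=c=1/3$ and $m=n$. Then $\lambda=1/6$, and \eqref{limit}
becomes
\begin{align}
\frac{\log|Z_{n,n}|-n\log27}{\big(42\,\zeta(3)\,n\big)^{1/3}}\longrightarrow\chi\;,
\end{align}
where $\zeta(3)$ is the Riemann zeta value. The cancellations in this model are
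exponentially strong. The two weights leaving each site add up to one, so the
sum of $Z_{i,j}$ over the antidiagonal $i+j=2n$ is exactly $1$, although its
middle term has modulus $27^{\,n+o(n)}$.

The strong coupling weights thus give a planar polymer with interference whose
fluctuations provably follow the same law as in the positive solvable cases. The
formula \eqref{exact} holds for all $a$ and $b$, while the contour estimates
leading to \eqref{limit} use $a=b$. We have not treated the limit for $a\neq b$,
real weights with random signs, or laws of the disorder other than \eqref{law}.

\begin{thebibliography}{99}

\bibitem{TW} C.~A.~Tracy and H.~Widom, Level-spacing distributions and the Airy
kernel, Commun. Math. Phys. {\bf159} (1994) 151.

\bibitem{BCR} A.~Borodin, I.~Corwin and D.~Remenik, Log-gamma polymer free energy
fluctuations via a Fredholm determinant identity, Commun. Math. Phys. {\bf324}
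(2013) 215.

\bibitem{BC} G.~Barraquand and I.~Corwin, Random-walk in Beta-distributed random
environment, Probab. Theory Relat. Fields {\bf167} (2017) 1057, arXiv:1503.04117.

\bibitem{NSS} V.~L.~Nguyen, B.~Z.~Spivak and B.~I.~Shklovskii, Tunnel hopping in
disordered systems, Sov. Phys. JETP {\bf62} (1985) 1021.

\bibitem{MKSW} E.~Medina, M.~Kardar, Y.~Shapir and X.~R.~Wang, Interference of
directed paths in disordered systems, Phys. Rev. Lett. {\bf62} (1989) 941.

\bibitem{Zhang} Y.-C.~Zhang, Directed polymers with complex amplitudes, Phys. Rev.
Lett. {\bf62} (1989) 979.

\bibitem{SOP} A.~M.~Somoza, M.~Ortu\~no and J.~Prior, Universal distribution
functions in two-dimensional localized systems, Phys. Rev. Lett. {\bf99} (2007)
116602.

\bibitem{CD} J.~Cook and B.~Derrida, Lyapunov exponents of large, sparse random
matrices and the problem of directed polymers with complex random weights,
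J. Stat. Phys. {\bf61} (1990) 961.

\bibitem{DES} B.~Derrida, M.~R.~Evans and E.~R.~Speer, Mean field theory of
directed polymers with random complex weights, Commun. Math. Phys. {\bf156}
(1993) 221.

\bibitem{MM} L.~Medina-Espinosa and G.~R.~Moreno Flores, Directed polymers in
complex-valued random environments on the tree, arXiv:2310.02209.

\bibitem{Kels} A.~P.~Kels, A new solution of the star-triangle relation,
J. Phys. A {\bf47} (2014) 055203.

\bibitem{BMS} V.~V.~Bazhanov, V.~V.~Mangazeev and S.~M.~Sergeev, Faddeev--Volkov
solution of the Yang--Baxter equation and discrete conformal symmetry, Nucl. Phys.
B {\bf784} (2007) 234; Exact solution of the Faddeev--Volkov model, Phys. Lett. A
{\bf372} (2008) 1547.

\bibitem{DKO} S.~Derkachov, V.~Kazakov and E.~Olivucci, Basso--Dixon correlators in
two-dimensional fishnet CFT, JHEP {\bf04} (2019) 032, arXiv:1811.10623.

\bibitem{DF} Vl.~S.~Dotsenko and V.~A.~Fateev, Conformal algebra and multipoint
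correlation functions in 2D statistical models, Nucl. Phys. B {\bf240} (1984) 312.

\bibitem{Aomoto} K.~Aomoto, On the complex Selberg integral, Quart. J. Math.
{\bf38} (1987) 385.

\bibitem{Deligne} P.~Deligne, Un th\'eor\`eme de finitude pour la monodromie, in
{\it Discrete Groups in Geometry and Analysis}, Progr. Math. {\bf67},
Birkh\"auser (1987) 1.

\bibitem{Katz} N.~M.~Katz, {\it Exponential Sums and Differential Equations}, Ann.
of Math. Studies {\bf124}, Princeton University Press (1990).

\bibitem{MN} V.~F.~Molchanov and Yu.~A.~Neretin, A pair of commuting
hypergeometric operators on the complex plane and bispectrality, arXiv:1812.06766.

\bibitem{TLD} T.~Thiery and P.~Le Doussal, Exact solution for a random walk in a
time-dependent 1D random environment: the point-to-point Beta polymer, J. Phys. A
{\bf50} (2017) 045001, arXiv:1605.07538.

\end{thebibliography}

\end{document}
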